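# Ogata's $H^3$ index is a complete invariant of two-dimensional SPT phases

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ogata attached an index in $H^3(G,\mathbb T)$ to symmetry protected topological (SPT) phases of two-dimensional quantum spin systems with a finite on-site symmetry group $G$. We prove that, whenever $G$ acts faithfully, this index is a bijection from the set of phases onto $H^3(G,\mathbb T)$. The result holds for the original definition of a phase by gapped paths of finite-range interactions. It needs no ancillas, no translation invariance and no symmetric entangler. We also classify the phases for non-faithful actions and prove the corresponding theorem for finite-depth circuits.

## 1. Introduction

### Setting

Let $\mathcal A$ be the spin algebra on $\mathbb Z^2$ with site space $\mathbb C^d$, $d\ge2$. Let $U$ be a unitary representation of a finite group $G$ on $\mathbb C^d$, and $\beta$ the induced on-site action. Write $\Pi_X$ for the tracial conditional expectation onto $\mathcal A_X$.

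Following [O], let $\mathcal P_{UG}$ be the set of uniformly bounded finite-range interactions $\Phi$ with a unique gapped ground state $\omega_\Phi$. Let $\mathcal P_{UG\beta}$ be the subset of $\beta$-invariant ones. One writes $\Phi\sim\Phi'$ if they are joined by a path $\Phi(s)$ in $\mathcal P_{UG}$ such that:

* **(P1)** The range is uniformly bounded. The terms are $C^1$ in $s$, uniformly bounded together with their derivatives, and have uniformly convergent difference quotients.
* **(P2)** The gap is bounded below.
* **(P3)** For some $0<\eta<1$, the function $s\mapsto\omega_{\Phi(s)}(A)$ is differentiable, with derivative bounded by $C\big(\|A\|+\sup_n e^{n^\eta}\|A-\Pi_{[-n,n]^2}A\|\big)$, whenever this is finite.

One writes $\Phi\sim_\beta\Phi'$ if the path lies in $\mathcal P_{UG\beta}$. Let $\mathcal P_{SL\beta}$ consist of the $\Phi\in\mathcal P_{UG\beta}$ that are $\sim$-equivalent to an on-site interaction. The SPT phases are the elements of $\mathcal P_{SL\beta}/\!\sim_\beta$.

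### Previous results

The classification by group cohomology was proposed by Chen, Gu, Liu and Wen [CGLW]. Ogata [O] constructed an invariant
$$h:\mathcal P_{SL\beta}/\!\sim_\beta\ \longrightarrow H^3(G,\mathbb T).$$
Sopenko [S] independently constructed an index for invariant invertible states. Neither result says that equal indices imply equal phases. In one dimension, completeness of the analogous index for states is known [O1, KSY].

The strongest completeness result in two dimensions that I know is due to Bols, De Roeck, De Wilde and Carvalho [BDDC]. They consider states prepared from an invariant product state by a *symmetric entangler*, that is, a finite-depth circuit which as a whole commutes with $\beta$. They prove that such states are classified by $H^3(G,\mathbb T)$ when ancillas are allowed. They state that completeness in general is open, as is the existence of symmetric entanglers. Related homotopy-theoretic work includes Kubota's construction of Kitaev's spectrum [Ku] and a classification up to blend equivalence by Czajka, Geiko and Thorngren [CGT].

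### New results

Let $G_0=\{g:U(g)\text{ is scalar}\}$ be the kernel of $\beta$, and put $\Gamma=G/G_0$.

**Theorem A.** *There is a bijection $\bar h:\mathcal P_{SL\beta}/\!\sim_\beta\ \to H^3(\Gamma,\mathbb T)$ whose composite with inflation to $H^3(G,\mathbb T)$ is Ogata's index $h$. In particular, if $\beta$ is faithful, then*
$$\Phi\sim_\beta\Phi'\iff h(\Phi)=h(\Phi')\qquad(\Phi,\Phi'\in\mathcal P_{SL\beta}),$$
*and every class in $H^3(G,\mathbb T)$ occurs on the given spin system.*

Theorem A follows from a result about states and a result about Hamiltonians. An *LGA* (locally generated automorphism) is the time-one evolution of an interaction with stretched-exponential decay; see Section 2. A state is *short-range entangled* (SRE) if it is the image of a pure product state under an LGA. An *SPT state* is an invariant SRE state. It is a *circuit SPT state* if the LGA can be taken to be a finite-depth circuit. An LGA or circuit is called *symmetric* if each of its terms or gates is invariant.

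**Theorem B.** *There is a map $\bar h$ from SPT states onto $H^3(\Gamma,\mathbb T)$, inflating to $h$, with the following properties.*

1. *Two SPT states have the same $\bar h$ if and only if they are related by a symmetric LGA.*
2. *Two circuit SPT states have the same $\bar h$ if and only if they are related by a symmetric circuit. Every value of $\bar h$ is attained by a circuit SPT state.*

**Theorem C.** *Let $\Phi,\Phi'\in\mathcal P_{UG\beta}$ have SRE ground states related by a symmetric LGA. Then $\Phi\sim_\beta\Phi'$.*

For the next statement, allow site-dependent representations of bounded dimension. *Stable* equivalence also allows stacking with products of invariant vectors and equivariant on-site identifications. A state is *invertible* if its stack with some other state is SRE.

**Corollary D.** *Let $G$ be any finite group.*

1. *The monoid of circuit SPT states modulo stable equivalence by symmetric circuits is isomorphic to $H^3(G,\mathbb T)$. The same holds for SPT states and symmetric LGAs.*
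2. *After adding ancillas, every circuit SPT state has a symmetric entangler.*
3. *Let $\mathcal I_G$ be the monoid of invariant invertible states modulo stable equivalence by symmetric LGAs. Then $\mathcal I_G\cong\mathcal I_{\{1\}}\times H^3(G,\mathbb T)$.*

Parts 1 and 2 answer the questions of [BDDC] in their stable setting. We do not compute $\mathcal I_{\{1\}}$.

### Method and credits

A disentangler of an invariant state has $|G|$ conjugates, and each of them disentangles the state. We choose one conjugate on each large square and repair the state along the resulting domain walls. We then take the superposition of all choices, recording each choice in a site that has just been disentangled. This operation is a symmetric circuit. Up to a small error it leaves only local phase factors, and these are classified by $H^3$. A Newton iteration removes the error.

The guiding picture is that of decorated domain walls [CLV, GJF], run backwards. Gates controlled by group-valued ancillas were used for symmetries of spin chains in [SS, BDDC1]. Our model states generalize those of [CGLW], and their cocycle is obtained by descent as in [EN]. The Möbius inversion below is the one used to prove the Hammersley–Clifford theorem. Sections 6 and 7 draw on ideas from gap stability [BHM, MZ] and on the filtering of Hamiltonian terms due to Hastings and Kitaev [K, Appendix D].

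## 2. Preliminaries

We use the sup-metric on $\mathbb Z^2$, with balls $B_r(x)$ and $r$-neighbourhoods $Z^{+r}$. Automorphisms and unitaries act on states by $\gamma\rho=\rho\circ\gamma^{-1}$ and $u\rho=\rho(u^*\cdot u)$. Fix a unit vector $|+\rangle$ in the site space. Let $\omega_+$ be its product state, and put $q_x=1-|+\rangle\langle+|_x$.

### Locality

An *interaction of size $(C,\mu)$*, where $0<\mu<1$, is a family $H=(H_x)_{x\in\mathbb Z^2}$ of self-adjoint elements with
$$\|H_x\|\le C,\qquad \operatorname{dist}(H_x,\mathcal A_{B_r(x)})\le Ce^{-r^\mu}.$$
Telescoping with $\Pi_{B_r(x)}$ gives $H_x=\sum_rH_{x,r}$ with *local terms* $H_{x,r}\in\mathcal A_{B_r(x)}$.

An LGA is the time-one evolution of a time-dependent interaction of uniform size whose terms are norm continuous in time. After regrouping terms and decreasing $\mu$, this is the class used in [O, §5]. LGAs form a group, as do symmetric LGAs.

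A *circuit* consists of finitely many layers of disjointly supported gates of uniformly bounded diameter. It is an LGA. It has *spread* at most $\ell$ if it and its inverse map $\mathcal A_Z$ into $\mathcal A_{Z^{+\ell}}$ for all $Z$.

We use the following standard consequences of Lieb–Robinson bounds [BMNS; NSY, §§3–6]. The constants $C',\mu'$ depend only on the constants in the hypotheses.

* **(L1)** For an LGA $\alpha$ and $A\in\mathcal A_Z$,
$$\operatorname{dist}(\alpha^{\pm1}(A),\mathcal A_{Z^{+r}})\le C'|Z|e^{-r^{\mu'}}\|A\|.$$
* **(L2)** If the generators of $\alpha$ and $\alpha'$ have the same local terms inside $Z^{+r}$, the same bound holds for $\|\alpha^{\pm1}(A)-\alpha'^{\pm1}(A)\|$.
* **(L3)** Let $\tau^H_u$ be the dynamics of $H$, and let $w$ be real with $|w(u)|\le Ce^{-\sqrt{|u|}}$. The bound (L1) also holds for
$$\mathcal F(A)=\int w(u)\tau^H_u(A)\,du,\qquad \mathcal J(A)=\int w(u)\int_0^u\tau^H_v(A)\,dv\,du .$$
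These maps, and LGAs, send interactions of size $(\varepsilon,\mu)$ to interactions of size $(C'\varepsilon,\mu')$. If generators of uniform size converge termwise in norm, the associated maps converge pointwise in norm.

For $X\subset\mathbb Z^2$, let $\alpha_X$ be the LGA generated by those local terms of $\alpha$ whose ball lies in $X$. For a circuit, we instead keep the gates inside $X$. For circuits the bounds (L1) and (L2) vanish for large $r$.

### Facts about Ogata's index

Theorem numbers refer to the January 2021 arXiv version of [O]. Let $\beta^U$ and $\beta^{RU}$ be the symmetry restricted to $\{x_2\ge0\}$ and $\{x_1,x_2\ge0\}$.

* **(O1)** If $\Phi\sim\Phi'$, their ground states are related by an LGA. If $\Phi\sim_\beta\Phi'$, the LGA can be taken symmetric [O, Theorem 5.1].
* **(O2)** The index $h(\omega)$ is defined for every SPT state and is invariant under symmetric LGAs [O, Theorems 3.1, 4.1, 5.2, 5.6]. By definition $h(\Phi)=h(\omega_\Phi)$.
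* **(O3)** Let $\omega_+$ be invariant and $D$ a circuit. Suppose $D\beta_g^UD^{-1}(\beta^U_g)^{-1}$ equals $\gamma_{g,L}\otimes\gamma_{g,R}$ up to an inner automorphism, with factors supported in the left and right halves of $\{|x_2|\le|x_1|\}$. Put $\hat\gamma_g=\gamma_{g,R}\beta_g^{RU}$. If
$$\hat\gamma_g\hat\gamma_h\hat\gamma_{gh}^{-1}=\operatorname{Ad}v_{g,h},\qquad v_{g,h}v_{gh,k}=c(g,h,k)\,\hat\gamma_g(v_{h,k})\,v_{g,hk},$$
then $h(D\omega_+)=[c]$ [O, Theorem 6.4].
* **(O4)** We have $h(\omega\otimes\omega')=h(\omega)h(\omega')$, and $h(\omega)=1$ if $\omega$ is $\beta^U$-invariant.

Both parts of (O4) follow directly from the definition in [O, §2]. For the first, tensor all the defining data. For the second, take $\tilde\beta_g=\beta_g^U$, $\eta_g=\mathrm{id}$ and $u_R(g,h)=1$ there.

### Two elementary lemmas

**Lemma 2.1.** *Let $\rho$ be a state and suppose $\delta=\sum_{x\in X}\rho(q_x)<1$. Then $\|\rho|_X-\omega_+|_X\|\le2\sqrt\delta$. If $\rho$ is pure and $X^c$ is finite, there is a unitary $w\in\mathcal A_{X^c}$ with $\|\rho-w\omega_+\|\le2\sqrt\delta$.*

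*Proof.* In the GNS representation, put $P=\prod_{x\in X}(1-q_x)$. Then $\|(1-P)\Omega\|^2\le\delta$, so the state of $P\Omega/\|P\Omega\|$ is within $2\sqrt\delta$ of $\rho$. Its restriction to $X$ is the pure state $\omega_+|_X$, so it has the form $\omega_+|_X\otimes\rho'$. If $\rho$ is pure, so is this vector state, and hence so is $\rho'$. ∎

**Lemma 2.2.** *Let $\rho$ be a state, $X\subset\mathbb Z^2$, and $(p_j)$ a countable family of positive elements. There are pure states $\chi$ on $X$ and $\chi'$ on $X^c$ with*
$$\sum_j(\chi\otimes\chi')(p_j)\le\sum_j(\rho|_X\otimes\rho|_{X^c})(p_j).$$

*Proof.* By Choquet's theorem, both restrictions are barycentres of probability measures on pure states. By monotone convergence, the right side is the average of the left side. ∎

### Standing assumption for Sections 3–6

**(R)** The site space contains orthonormal vectors $|g\rangle$, $g\in G$, with $U(k)|g\rangle=|kg\rangle$. We take $|+\rangle=|G|^{-1/2}\sum_g|g\rangle$.

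Section 8 reduces the general case to (R) by grouping sites.

## 3. Model states

Fix $L\in100\mathbb N$. Consider the square cell complex with vertex set $\mathcal V=L\mathbb Z^2$. Orient edges rightwards or upwards, and plaquettes counterclockwise. Let $I_v$ be the set of nine vertices within distance $L$ of $v$.

A *configuration* is a map $\sigma:\mathcal V\to G$. The group acts by left multiplication. The *support* of $\sigma$ is $\{v:\sigma_v\ne1\}$, and $\mathbf 1$ is the configuration with empty support. A *flip at $v$* is a pair $(\sigma',\sigma)$ of configurations that agree off $v$.

Let $\mathcal C^j$ be the multiplicative group of families $(f_c)$, indexed by $j$-cells, where $f_c$ is a $\mathbb T$-valued function of the values of $\sigma$ at the vertices of $c$. It is a $G$-module through $(gf)(\sigma)=f(g^{-1}\sigma)$. The cellular coboundary gives equivariant maps $\delta:\mathcal C^j\to\mathcal C^{j+1}$.

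For $\theta\in\mathcal C^2$ and a flip at $v$, put
$$\Theta_v=\prod_{Q\text{ with corner }v}\theta_Q,\qquad \nabla\theta(\sigma',\sigma)=\Theta_v(\sigma')/\Theta_v(\sigma).$$
Call $\theta$ *admissible* if $\nabla\theta$ is $G$-invariant.

Let $\sigma^T$ equal $\sigma$ on $T$ and $1$ elsewhere. For a $\mathbb T$-valued function $z$ and a finite set $S\subset\mathcal V$, define
$$z_S(\sigma)=\prod_{T\subset S}z(\sigma^T)^{(-1)^{|S\setminus T|}},\qquad\text{so that}\qquad z(\sigma^T)=\prod_{S\subset T}z_S(\sigma).\tag{3.1}$$
Here $z_S$ lies in the group $\mathcal M_S$ of functions $G^S\to\mathbb T$ that equal $1$ whenever some argument is $1$. This Möbius inversion identifies the functions on $G^T$ with $\prod_{S\subset T}\mathcal M_S$.

For $\theta\in\mathcal C^2$ and finitely supported $\sigma$, put $z^\theta(\sigma)=\prod_Q\theta_Q(\sigma)/\theta_Q(\mathbf 1)$.

**Lemma 3.1.** *The sequence $1\to\mathbb T\to\mathcal C^0\to\mathcal C^1\to\mathcal C^2$ is exact, and $\delta\mathcal C^1=\ker\nabla$.*

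*Proof.* By (3.1), $\mathcal C^\bullet$ is the product over $S$ of the complexes of $\mathcal M_S$-valued cochains on the cells whose vertex set contains $S$. For $S=\emptyset$ this is the cellular cochain complex of the plane, whose only cohomology is $\mathbb T$ in degree zero.

For $S\ne\emptyset$, the cells, if there are any, form one of three patterns: a vertex with its four edges and four plaquettes, an edge with its two plaquettes, or a single plaquette. In each case the only cohomology is $\mathcal M_S$ in degree two, detected by the product over the plaquettes. For $\theta\in\mathcal C^2$ that product is $(z^\theta)_S$.

So $\theta\in\delta\mathcal C^1$ if and only if $z^\theta\equiv1$, which is equivalent to $\nabla\theta\equiv1$. ∎

For admissible $\theta$, Lemma 3.1 successively gives $a_g\in\mathcal C^1$, $b_{g,h}\in\mathcal C^0$ and constants $c_\theta(g,h,k)$ with
$$\frac{\theta}{g\theta}=\delta a_g,\qquad \frac{a_g\cdot ga_h}{a_{gh}}=(\delta b_{g,h})^{-1},\qquad \frac{b_{g,h}\,b_{gh,k}}{gb_{h,k}\cdot b_{g,hk}}=c_\theta(g,h,k).\tag{3.2}$$

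**Lemma 3.2.** *The map $\theta\mapsto[c_\theta]$ is a homomorphism from the admissible elements onto $H^3(G,\mathbb T)$. Its kernel is $(\mathcal C^2)^G\cdot\ker\nabla$.*

*Proof.* Each $\mathcal C^j$ is the module of all $\mathbb T$-valued functions on a free $G$-set. It is therefore coinduced, and $H^i(G,\mathcal C^j)=0$ for $i\ge1$. By Lemma 3.1, the connecting maps give isomorphisms
$$(\mathcal C^2/\delta\mathcal C^1)^G\big/\operatorname{im}(\mathcal C^2)^G\cong H^1(G,\delta\mathcal C^1)\cong H^2(G,\delta\mathcal C^0)\cong H^3(G,\mathbb T).$$
Up to inversion, their composite is (3.2). ∎

For $\theta\in\mathcal C^2$, let $D_\theta$ be the circuit with one gate for each plaquette $Q$, acting on its four corner sites. The gate multiplies $|\sigma\rangle$ by $\theta_Q(\sigma)$ and is the identity on the orthogonal complement of these vectors. The gates commute. The *model state* is $\omega_\theta=D_\theta\omega_+$.

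Let $R_v$ be the projection onto $\operatorname{span}\{|g\rangle\}$ at $v$. Define
$$r_x=q_x\quad(x\notin\mathcal V),\qquad r_v=1-D_\theta\Big((1-q_v)\prod_{v'\in I_v}R_{v'}\Big)\quad(v\in\mathcal V).\tag{3.3}$$
These are commuting projections with $r_x\in\mathcal A_{B_L(x)}$, $\omega_\theta(r_x)=0$ and $r_x\ge D_\theta(q_x)$. Hence $\omega_\theta$ is the only state that vanishes on all of them.

On the sites $I_v$, the kernel of $r_v$ is spanned by the vectors
$$\sum_{\sigma_v\in G}\Theta_v(\sigma)|\sigma\rangle,\qquad\sigma|_{I_v\setminus\{v\}}\text{ fixed}.\tag{3.4}$$
So the $r_x$ and $\omega_\theta$ depend only on $\nabla\theta$, and they are invariant when $\theta$ is admissible.

**Proposition 3.3.** *For admissible $\theta$ we have $h(\omega_\theta)=[c_\theta]$. Two such model states with the same $L$ and the same index are related by a symmetric circuit.*

*Proof.* Stack with a copy of $\mathbb C[G]$ at each site, in the state $|+\rangle$. At each vertex, swap the range of $R_v$ with this copy, and act as the identity on $\ker R_v\otimes\mathbb C[G]$. These gates are invariant. They leave the original system in the state $\omega_+$ and the new one in the model state. By (O2) and (O4), we may assume that the site space is $\mathbb C[G]$.

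Now $D_\theta\beta_g^UD_\theta^{-1}(\beta_g^U)^{-1}$ is the diagonal circuit with gates $\theta_Q/\beta_g^U(\theta_Q)$. The gates of plaquettes below $x_2=-L$ are trivial. The gates above $x_2=0$ are $(\delta a_g)_Q$, and they telescope to the gates $a_{g,e}$ on the horizontal axis.

Let $A_g$ be the circuit of the gates $a_{g,e}$ on the half-axis $x_1\ge L$. Let $T$ be the circuit of the gates $\theta_Q$ in the half-row $x_1\ge L$, $-L\le x_2\le0$. Then (O3) applies with
$$\hat\gamma_g=TA_g\beta_g^{RU}T^{-1}$$
and the analogous choice on $x_1\le-L$. Indeed, the finitely many remaining gates give an inner automorphism.

By (3.2) and telescoping, $\hat\gamma_g\hat\gamma_h\hat\gamma_{gh}^{-1}=\operatorname{Ad}v_{g,h}$, where $v_{g,h}$ is the component of $b_{g,h}$ at $(L,0)$. Since $\hat\gamma_g(v_{h,k})=gv_{h,k}$, we obtain $h(\omega_\theta)=[c_\theta]$.

If $[c_\theta]=[c_{\theta'}]$, Lemma 3.2 gives $\nabla\theta'=\nabla(\iota\theta)$ with $\iota\in(\mathcal C^2)^G$. Then $\omega_{\theta'}=D_\iota\omega_\theta$, and the gates of $D_\iota$ are invariant. ∎

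The next lemma turns approximately consistent phases into an admissible $\theta$.

**Lemma 3.4.** *Let $m$ be a $G$-invariant complex function on flips whose value on a flip at $v$ depends only on the restrictions to $I_v$. Suppose there is a $\mathbb T$-valued function $z$, defined on configurations whose support has at most nine points, such that*
$$|m(\sigma',\sigma)-z(\sigma')/z(\sigma)|\le\varepsilon$$
*for all flips between such configurations. If $\varepsilon$ is small enough, there is an admissible $\theta$ with $\nabla\theta=m+O(\varepsilon)$. The threshold and the constant depend only on $|G|$.*

*Proof.* Call a nonempty $S\subset\mathcal V$ *small* if it consists of corners of one plaquette. Assign each small set to one such plaquette. Let $\theta[z]_Q$ be the product of the $z_S$ over the sets assigned to $Q$.

A nonempty $S\subset I_v$ that is not small contains points $y,y'$ with $y'\notin I_y$. By (3.1), $z_S(\sigma)$ is then a product of at most $2^7$ factors
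$$\left(\frac{z(\sigma^{T\cup\{y,y'\}})/z(\sigma^{T\cup\{y'\}})}{z(\sigma^{T\cup\{y\}})/z(\sigma^T)}\right)^{\pm1}.$$
The numerator and denominator are within $\varepsilon$ of the same value of $m$. Hence $z_S=1+O(\varepsilon)$.

To compare $m$ and $\nabla\theta[z]$ on a flip at $v$, we may assume that both configurations are supported in $I_v$. Then (3.1) gives
$$\nabla\theta[z]=m+O(\varepsilon).\tag{3.5}$$

Put $\theta^0=\theta[z]$ and $\kappa=\prod_g(g\theta^0/\theta^0)$. Since $m$ is invariant, $\nabla\kappa=1+O(\varepsilon)$. Put $\kappa'=\theta[z^\kappa]$. The proof of (3.5) did not use invariance, so its case $\varepsilon=0$ gives $\nabla\kappa'=\nabla\kappa$. Each value of $\kappa'$ is a product of boundedly many values of $(\nabla\kappa)^{\pm1}$, so $\kappa'=1+O(\varepsilon)$.

Set $\theta=\theta^0\cdot(\kappa')^{1/|G|}$, using the principal root. Then $\nabla\theta=m+O(\varepsilon)$, and $(\nabla\theta)^{|G|}=\prod_g\nabla(g\theta^0)$ is invariant. Each value of $\nabla(g\theta)/\nabla\theta$ is therefore a $|G|$-th root of unity of the form $1+O(\varepsilon)$. For small $\varepsilon$ it equals $1$. ∎

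## 4. An equivariant family of disentanglers

We first show that a domain wall can be cut by a local unitary. The notation $O(n^{-\infty})$ means $O(n^{-p})$ for every $p$.

**Lemma 4.1.** *Let $\varphi=\gamma\omega_+$ with $\gamma$ an LGA, and suppose $\varphi(q_x)\le Ce^{-|x_2|^\mu}$. For each $n$ there are a unitary $u\in\mathcal A_{B_n(0)}$ and states $\chi,\chi'$ on the half-planes $\{x_1<0\}$, $\{x_1\ge0\}$ such that*
$$\|u\varphi-\chi\otimes\chi'\|=O(n^{-\infty}).$$
*The constants depend only on $C$, $\mu$ and the size of the generator of $\gamma$.*

*Proof.* Put $p_x=\gamma(q_x)$, so that $\varphi(p_x)=0$. Let $\varphi'$ be the product of the restrictions of $\varphi$ to the two half-planes. By (L1), $p_x$ is within $O(|x|^{-\infty})$ of $\mathcal A_B$, where $B=B_{|x|/2}(x)$.

If $B$ lies in one half-plane, then $\varphi'|_B=\varphi|_B$. Otherwise $|y_2|\ge|x|/2$ for all $y\in B$. By Lemma 2.1, $\varphi|_B$ is then within $O(|x|^{-\infty})$ of the product state $\omega_+|_B$, and hence so is $\varphi'|_B$. In both cases $\varphi'(p_x)=O(|x|^{-\infty})$.

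Lemma 2.2 gives pure states $\chi,\chi'$ with $\sum_{|x|>n/2}(\chi\otimes\chi')(p_x)=O(n^{-\infty})$. Apply Lemma 2.1 to the pure state $\gamma^{-1}(\chi\otimes\chi')$. For large $n$ we obtain a unitary $w\in\mathcal A_{B_{n/2}(0)}$ with
$$\|\chi\otimes\chi'-\gamma(w)\varphi\|=O(n^{-\infty}).$$
By (L1) and polar decomposition, $\gamma(w)$ is within $O(n^{-\infty})$ of a unitary in $\mathcal A_{B_n(0)}$. ∎

Fix an SPT state $\omega=\alpha\omega_+$. The conjugates $\alpha^g=\beta_g\alpha\beta_g^{-1}$ also satisfy $\alpha^g\omega_+=\omega$.

In this section and the next, $\approx$ denotes equality up to $O(L^{-\infty})$ in norm, **uniformly in positions and configurations**. Put $n=L/100$. We use the following sets of sites.

* The square around a vertex $v$ is $F_v=v+[-L/2,L/2)^2$.
* The plaquette with lower left corner $v$ is identified with $Q=v+[0,L)^2$, and $Q^\circ=Q\setminus\{v\}$.
* The midpoint of an edge $e$ is $o_e$.

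The squares $F_v$ tile the lattice, as do the plaquettes. The sets $Q^\circ$ and $B_n(o_e)$ contain no vertex.

**Proposition 4.2.** *There are unitaries $C_v(\sigma)\in\mathcal A_{F_v}$, $u_e(\sigma)\in\mathcal A_{B_n(o_e)}$ and $w_Q(\sigma)\in\mathcal A_{Q^\circ}$ with the following properties.*

1. *Each depends only on the values of $\sigma$ at the vertices of its cell. Replacing $\sigma$ by $g\sigma$ applies $\beta_g$ to it.*
2. *Let $V_\sigma$ be the circuit that applies all $C_v$, then all $u_e$, then all $w_Q$. Then $(V_\sigma\omega)(q_x)\approx0$ for all $x$.*

*Proof.* The group acts freely on the configurations of each cell. For each cell we choose a unitary for one configuration in each orbit and define the others by applying $\beta_g$. This gives property 1. All the requirements imposed below are preserved by this extension.

*Vertices.* Let $C_v(\sigma)$ implement $(\alpha^{\sigma_v}_{F_v})^{-1}$. Let $\varphi_\sigma=\gamma_\sigma\omega_+$ be the state after this layer. The LGA $\gamma_\sigma=(\bigotimes_v\alpha^{\sigma_v}_{F_v})^{-1}\alpha$ has a generator of size independent of $L$ and $\sigma$. Since $\omega(\alpha^g(q_x))=0$, (L2) gives
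$$\varphi_\sigma(q_x)\approx0\quad\text{whenever }B_n(x)\text{ lies in one square }F_v.\tag{4.1}$$

*Edges.* Let $e$ join $v$ and $v'$. Let $X\supset F_v$ and $X'\supset F_{v'}$ be the complementary half-planes separated by the perpendicular bisector of $e$. Consider
$$\varphi_e=(\alpha_X^{\sigma_v}\otimes\alpha_{X'}^{\sigma_{v'}})^{-1}\omega .$$
By (L2), $\varphi_e(q_x)$ decays as a stretched exponential in the distance from the bisector. Apply Lemma 4.1 with origin $o_e$, exchanging the coordinates if necessary. We get $u_e\in\mathcal A_{B_n(o_e)}$ such that $u_e\varphi_e$ is $\approx$ a product across the line containing $e$.

Let $\psi=\psi_\sigma$ be the state after the first two layers. By (L2), $\varphi_\sigma\approx\varphi_e$ on $B_{8n}(o_e)$. Therefore
$$\psi|_{B_{8n}(o_e)}\approx\text{a product between the two plaquettes adjacent to }e.\tag{4.2}$$

*Plaquettes.* We show that $\psi|_{Q^\circ}$ is $\approx$ a pure state. Write $\psi=\gamma'\omega_+$, where $\gamma'$ is $\gamma_\sigma$ followed by the edge layer. Put
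$$p_x=\gamma'(q_x),\qquad \psi'=\psi|_{Q^\circ}\otimes\psi|_{(Q^\circ)^c}.$$
Then $\psi(p_x)=0$, and $p_x$ is within $O(r^{-\infty})$ of $\mathcal A_{B_{2n+r}(x)}$.

We claim that $\psi'|_B\approx\psi|_B$ for every ball $B$ of radius $3n$. This is clear unless $B$ meets both $Q^\circ$ and its complement. In that case there are two possibilities.

* If $B$ is within distance $2n$ of the midpoint $o_e$ of a side of $Q$, then $B\subset B_{8n}(o_e)$, and (4.2) applies.
* Otherwise, $B$ contains a corner of $Q$ or crosses a side away from its midpoint, and $B^{+2n}$ lies in a single square $F_v$. So $B$ meets no edge gate. By (4.1) and Lemma 2.1, $\psi|_B\approx\omega_+|_B$, which is a product.

The claim gives $\psi'(p_x)\approx0$ for the $O(L^2)$ sites within distance $L$ of $Q$. For the other sites, approximate $p_x$ in $\mathcal A_{Q^c}$. This gives $\psi'(p_x)=O(\operatorname{dist}(x,Q)^{-\infty})$. Hence $\sum_x\psi'(p_x)\approx0$.

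By Lemma 2.2 there are pure states $\chi$ on $Q^\circ$ and $\chi'$ on its complement with $\sum_x(\chi\otimes\chi')(p_x)\approx0$. Lemma 2.1, applied to $\gamma'^{-1}(\chi\otimes\chi')$ with $X=\mathbb Z^2$, gives $\chi\otimes\chi'\approx\psi$. Thus $\psi|_{Q^\circ}\approx\chi$.

The restriction $\psi_\sigma|_{Q^\circ}$ involves only the gates of the four sides and four corners of $Q$. So it depends only on the four corner values of $\sigma$, and it does so equivariantly. Choose $w_Q$ to map a nearest pure state to $\omega_+|_{Q^\circ}$. This proves property 2 on each $Q^\circ$. At the vertex sites it follows from (4.1). ∎

## 5. A symmetric circuit that almost reaches a model state

**Proposition 5.1.** *For all large $L$ there are an admissible $\theta$ and a symmetric circuit $W$ of spread at most $3L$ such that the projections (3.3) satisfy $(W\omega)(r_x)\approx0$. If $\alpha$ is a circuit, then $W\omega=\omega_\theta$ for all large $L$.*

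*Proof.* Let $\Omega$ be the GNS vector of $\omega$. For finite $\Lambda\subset\mathcal V$, let $V_\sigma^\Lambda$ be the unitary obtained by keeping only the gates whose cells have all their vertices in $\Lambda$.

**Step 1: the phases.** For a flip at $v$ and $\Lambda\supset I_v$, put
$$M(\sigma',\sigma)=V^\Lambda_{\sigma'}(V^\Lambda_\sigma)^* .$$
In this product, all gates of the first layer cancel except those at $v$. Next, all edge gates cancel except those of the four edges at $v$. Finally, all plaquette gates cancel except those of the four plaquettes at $v$. So $M$ is independent of $\Lambda$, is supported in these four plaquettes, and depends only on the restrictions to $I_v$. It is also equivariant.

With $\Lambda$ large enough, the same formula defines $M$ for configurations that differ at finitely many vertices. We have
$$M(\sigma'',\sigma')M(\sigma',\sigma)=M(\sigma'',\sigma),\qquad M(\sigma',\sigma)V_\sigma\omega=V_{\sigma'}\omega .$$
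Define $m(\sigma',\sigma)=\omega_+(M(\sigma',\sigma))$. This function is $G$-invariant.

Suppose that $\sigma,\sigma'$ differ at no more than nine vertices. Let $X$ be the union of the adjacent plaquettes, and put $P_X=\prod_{x\in X}(1-q_x)$. Both $V_\sigma\omega$ and $V_{\sigma'}\omega$ are $\approx\omega_+$ on $X$, and $M\in\mathcal A_X$ maps one to the other. Hence
$$|m(\sigma',\sigma)|\approx1,\qquad M(\sigma',\sigma)P_X\approx m(\sigma',\sigma)P_X .\tag{5.1}$$
For flips between configurations whose supports have at most nine points, it follows that
$$m(\sigma',\mathbf 1)\approx m(\sigma',\sigma)\,m(\sigma,\mathbf 1).$$
Apply Lemma 3.4 with $z(\sigma)$ the phase of $m(\sigma,\mathbf 1)$. We obtain an admissible $\theta$ with $\nabla\theta\approx m$ on flips.

**Step 2: the circuit.** Write $C_v(g)$ for $C_v(\sigma)$ with $\sigma_v=g$, and define
$$T_v=|G|^{-1/2}\sum_{g}|g\rangle\langle+|_v\;C_v(g)\ \in\mathcal A_{F_v}.$$
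This operator is invariant, and
$$T_v^*T_v=|G|^{-1}\sum_gC_v(g)^*(1-q_v)C_v(g)\le1.$$
By (4.1), $\omega(1-T_v^*T_v)\approx0$. Polar decomposition in the finite-dimensional algebra of invariant elements of $\mathcal A_{F_v}$ gives an invariant unitary $W_v$ with $T_v=W_v|T_v|$. Since $(1-t)^2\le1-t^2$ on $[0,1]$,
$$\|(W_v-T_v)\Omega\|^2\le\omega(1-T_v^*T_v)\approx0.\tag{5.2}$$

Let $\hat u_e$ be the controlled gate that applies $u_e(\sigma)$ when the endpoint sites of $e$ are in the state $|\sigma\rangle$. On the orthogonal complement of these control states, let it be the identity. Define $\hat w_Q$ in the same way, controlled by the four corners. These gates are invariant by Proposition 4.2(1).

Let $W$ apply all $W_v$, then all $\hat u_e$, then all $\hat w_Q$. Within each family the gates commute, have diameter at most $L$, and can be arranged in at most four disjoint layers. So $W$ is a symmetric circuit of spread at most $3L$.

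**Step 3: the estimate.** Fix $x$ and let $\Lambda=\mathcal V\cap B_{10L}(x)$. Its cardinality is bounded independently of $L$. Define $W^\Lambda$ like $V_\sigma^\Lambda$. These truncations contain every gate that affects observables in $B_L(x)$. In particular, $(W\omega)(r_x)=\|r_xW^\Lambda\Omega\|^2$.

The $T_v$ are contractions with disjoint supports, and $u_e,w_Q$ do not act on vertex sites. So (5.2) gives
$$W^\Lambda\Omega\approx|G|^{-|\Lambda|/2}\sum_{\sigma\in G^\Lambda}E_\sigma V^\Lambda_\sigma\Omega,\qquad E_\sigma=\prod_{v\in\Lambda}|\sigma_v\rangle\langle+|_v .\tag{5.3}$$

If $x\notin\mathcal V$, then $r_x=q_x$ commutes with $E_\sigma$, and $q_xV_\sigma^\Lambda\Omega\approx0$ by Proposition 4.2(2).

If $x=v\in\mathcal V$, then (5.1) and Proposition 4.2(2) give, for every flip at $v$,
$$V^\Lambda_{\sigma'}\Omega=M(\sigma',\sigma)V^\Lambda_\sigma\Omega\approx\frac{\Theta_v(\sigma')}{\Theta_v(\sigma)}V^\Lambda_\sigma\Omega .$$
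Thus $V_\sigma^\Lambda\Omega\approx\Theta_v(\sigma)\xi_\sigma$, where the vector $\xi_\sigma$ does not depend on $\sigma_v$. By (3.4), $r_v\sum_{\sigma_v}\Theta_v(\sigma)E_\sigma=0$.

In both cases (5.3) yields $r_xW^\Lambda\Omega\approx0$.

**The circuit case.** Every error in Sections 4 and 5 originates in (L1) or (L2), applied at a distance of at least a constant times $L$. Lemmas 2.1 and 3.4 have zero error when their input has zero error. If $\alpha$ is a circuit, all errors therefore vanish for large $L$. Then $(W\omega)(r_x)=0$ for all $x$, so $W\omega=\omega_\theta$. ∎

## 6. Removing the error

**Proposition 6.1.** *For each LGA $\alpha$ there are constants $p_*,\ell_*$ with the following property. Let $\ell\ge\ell_*$ be an integer, and let $r_x\in\mathcal A_{B_\ell(x)}$ be commuting invariant projections. Let $W$ be a circuit of spread at most $\ell$ such that $\psi=W\alpha\omega_+$ is invariant and*
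$$\psi(r_x)^{1/2}\le\ell^{-p_*}\quad\text{for all }x.$$
*Then there is a symmetric LGA $\tau$ with $(\tau\psi)(r_x)=0$ for all $x$.*

*Proof.* Let $\mu$ be the exponent in (L1) for $\alpha$.

**One step.** Let $\Omega$ be the GNS vector of $\psi$. Assume only that $\|r_x\Omega\|\le\varepsilon\le1$ for all $x$, and that $e^{-\ell^\mu}\le\varepsilon^2$. Write $A\lesssim B$ for $A\le C\ell^pB$, where $C,p$ depend only on $\alpha$.

Put $\gamma=W\alpha$. If $A\in\mathcal A_Z$ and $\operatorname{diam}Z=O(\ell)$, then (L1) gives
$$\|\gamma^{\pm1}(A)-\Pi_{Z^{+2\ell}}\gamma^{\pm1}(A)\|\lesssim\varepsilon^2\|A\|.\tag{6.1}$$
For $|x-y|>6\ell$, the resulting approximations of $\gamma^{-1}(r_x)$ and $\gamma^{-1}(r_y)$ have disjoint supports. Since $\omega_+$ is a product state,
$$\|r_xr_y\Omega\|\lesssim\varepsilon^2\qquad(|x-y|>6\ell).\tag{6.2}$$

Order $\mathbb Z^2$ lexicographically and define invariant projections
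$$s_x=r_x\prod_{y<x,\ |y-x|\le6\ell}(1-r_y)\ \in\mathcal A_{B_{7\ell}(x)}.$$
Let $J\supset B_{6\ell}(z)$ have diameter $O(\ell)$. The operator $r_z(1-\sum_{x\in J}s_x)$ is a function of the commuting projections $r_y$, $y\in J^{+6\ell}$, and is bounded by $|J|$. It vanishes unless two of these projections, at distance greater than $6\ell$, both equal $1$. Indeed, if $r_z=1$ and there is no such pair, then exactly one $s_x$ equals $1$, namely the one at the least $x$ with $r_x=1$. So (6.2) gives
$$\Big\|r_z\Big(1-\sum_{x\in J}s_x\Big)\Omega\Big\|\lesssim\varepsilon^2.\tag{6.3}$$

Next we construct invariant anti-self-adjoint operators $K_x\in\mathcal A_{B_{11\ell}(x)}$ with
$$\|K_x\|\lesssim\varepsilon,\qquad\|(K_x-s_x)\Omega\|\lesssim\varepsilon^2.\tag{6.4}$$
Put $B=B_{9\ell}(x)$, $s'=\Pi_B\gamma^{-1}(s_x)$, $P=|+\rangle\langle+|_B$ and $K'=[s',P]$. By (6.1) and $s_x\le r_x$,
$$\|K'\|\le2\,\omega_+(s'^2)^{1/2}\lesssim\varepsilon,\qquad\|(K'-s')|+\rangle_B\|=|\omega_+(s')|\lesssim\varepsilon^2.$$
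Hence $\Pi_{B_{11\ell}(x)}\gamma(K')$ satisfies the bounds (6.4). Since $\psi$ and $s_x$ are invariant, its average over $G$ satisfies them too. Let $K_x$ be this average.

Tile the lattice by squares of side $24\ell$. To each tile attach the gate $\exp(-\sum_{x\in\text{tile}}K_x)$. Four-colouring the tiles gives a symmetric circuit $S$ of spread at most $184\ell$.

Let $S_z$ be the ordered product of the gates whose tiles meet $B_{200\ell}(z)$, and let $J$ be the union of these tiles. Taylor expansion gives $\|S_z-1+\sum_{x\in J}K_x\|\lesssim\varepsilon^2$. By (6.3) and (6.4),
$$(S\psi)(r_z)^{1/2}=\|r_zS_z\Omega\|\le C\ell^p\varepsilon^2,\tag{6.5}$$
with $C,p$ depending only on $\alpha$.

**Iteration.** Fix an integer $b\ge200$ with $b^\mu\ge2$. Put
$$p_*=2p+2,\qquad \ell_j=b^j\ell,\qquad\varepsilon_j=\ell^{-p_*(3/2)^j}.$$
For $\ell$ large and all $j\ge0$,
$$e^{-\ell_j^\mu}\le\varepsilon_j^2,\qquad C\ell_j^p\varepsilon_j^2\le\varepsilon_{j+1}.$$
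The first inequality uses $\ell_j^\mu\ge2^j\ell^\mu$, and the second uses $(3/2)^j\ge1+j/2$.

The circuit $SW$ has spread at most $b\ell$, so the step can be repeated with the same $\alpha$ and the same $r_x$. We obtain symmetric circuits $S^{(j)}$ with
$$(S^{(j)}\cdots S^{(0)}\psi)(r_x)^{1/2}\le\varepsilon_{j+1}.$$

Run the four layers of $S^{(j)}$ during the time interval $[1-2^{-j},1-2^{-j-1}]$, switching each on and off continuously. During this interval the term of the generator at $x$ is supported in $B_{11\ell_j}(x)$ and has norm at most $C2^j\ell_j^{O(1)}\varepsilon_j$. Moreover $\varepsilon_j=\exp(-c\,\ell_j^{\mu'})$, where $b^{\mu'}=3/2$ and $c>0$ is independent of $j$. So the generator has uniform size and extends continuously by zero at time $1$.

Its evolution $\tau$ is a symmetric LGA. By continuity in time, $(\tau\psi)(r_x)=0$. ∎

Apply Proposition 6.1 with $\ell=3L$ to the output of Proposition 5.1. This gives the following normal form.

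**Corollary 6.2.** *Assume (R). For every SPT state $\omega$ and all large $L\in100\mathbb N$, a symmetric LGA maps $\omega$ to a model state $\omega_\theta$ with $\theta$ admissible at scale $L$. For a circuit SPT state, a symmetric circuit does so.*

## 7. From states to finite-range Hamiltonians

This section does not assume (R), and $|+\rangle$ is arbitrary. Let $N$ be the interaction $(q_x)$, and put $N_X=\sum_{x\in X}q_x$.

We say that $\rho$ is a *ground state of $H$ with gap $\Delta$* if, for all local $A$,
$$\rho(A^*[H,A])\ge\Delta\big(\rho(A^*A)-|\rho(A)|^2\big).$$
The case $\Delta=0$ defines ground states. We have $\|[H,A]\|\le C|Z|\|A\|$ for $A\in\mathcal A_Z$. So the inequality extends to observables with stretched-exponential tails, and the notion is covariant under LGAs.

For finite-range interactions with a unique ground state, this agrees with the gap condition of [O]. Indeed, local observables form a core, and uniqueness forces the kernel of the GNS Hamiltonian to be one-dimensional.

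For a given $\Delta>0$, choose $w$ in (L3) even, with integral $1$ and Fourier transform supported in $(-\Delta/4,\Delta/4)$ [BMNS].

Call $H$ *reduced* if $\omega_+(H_x^2)=0$ for all $x$. Let $\mathbb E_B:\mathcal A\to\mathcal A_B$ be the partial expectation in $\omega_+$ outside $B$. For reduced $H$, telescoping with $\mathbb E_{B_r(x)}$ writes $H$ as a sum of terms $h_B$, indexed by balls, each of which annihilates $|+\rangle_B$. If $H$ has size $(\varepsilon,\mu)$, then
$$\pm h_B\le\|h_B\|N_B,\qquad\sup_y\sum_{B\ni y}(1+\operatorname{rad}B)^3\|h_B\|\le C_\mu\,\varepsilon .\tag{7.1}$$

**Lemma 7.1.** *Suppose $\omega_+(A^*[H,A])\ge c\,\omega_+(A^*[N,A])$ for all local $A$, with $c>0$. Then $\omega_+$ is the unique ground state of $H$, and it has gap $c$.*

*Proof.* The gap is immediate, since $N$ has gap $1$. Replace $H_x$ by $\mathcal F(H_x)-\omega_+(H_x)$, with $\Delta=c$. This does not change the derivation $[H,\cdot]$, which commutes with its own dynamics. By the gap, the new interaction is reduced. Write it as $\sum_B h_B$.

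Let $\rho$ be a ground state and $\Lambda$ a finite set. Put
$$\rho'=\omega_+|_\Lambda\otimes\rho|_{\Lambda^c},\qquad\rho''=\rho|_\Lambda\otimes\omega_+|_{\Lambda^c}.$$
Let $\sum'$ denote the sum over balls that meet both $\Lambda$ and $\Lambda^c$. Sum the ground state inequality for $\rho$ over $A_i=|+\rangle\langle i|_\Lambda$, where $|i\rangle$ runs through an orthonormal basis. This gives
$$\sum_{B\subset\Lambda}\rho(h_B)\le{\sum}'(\rho'-\rho)(h_B).$$
The state $\rho''$ is a mixture of states $\omega_+(A^*\cdot A)$ with $A\in\mathcal A_\Lambda$. So the hypothesis gives
$$c\,\rho(N_\Lambda)\le\sum_{B\subset\Lambda}\rho(h_B)+{\sum}'\rho''(h_B).$$
Combine these inequalities with (7.1) and the identity $(\rho'+\rho'')(N_B)=\rho(N_B)$. We obtain
$$c\,\rho(N_\Lambda)\le2{\sum}'\|h_B\|\,\rho(N_B).\tag{7.2}$$

Let $f(y)=(1+|y|/R)^{-3}$ with $R\ge1$, and put $\Sigma=\sum_yf(y)\rho(q_y)<\infty$. For $y$ in a ball $B$ of radius $r$,
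$$\max_Bf-\min_Bf\le Cr^3R^{-1}f(y).$$
Apply (7.2) to $\Lambda=\{f>t\}$ and integrate over $t>0$. With (7.1), this gives $c\Sigma\le C'R^{-1}\Sigma$, where $C'$ is independent of $R$. For large $R$ it follows that $\Sigma=0$. Hence $\rho=\omega_+$. ∎

In the next lemma the perturbation is proportional to $\lambda_s$. This makes the estimate uniform as $\lambda_s\to0$, so no stability assumption on $K_s$ is needed.

**Lemma 7.2.** *Given $C,\mu,\Delta$, there is $\varepsilon>0$ with the following property. Let interactions $K_s,V_s$ and numbers $\lambda_s\in[0,1]$ depend affinely on $s\in[0,1]$. Suppose that:*

* *$K_s$ has size $(C,\mu)$, and $V_s$ has size $(\varepsilon\lambda_s,\mu)$;*
* *$\omega_+$ is a ground state of $K_s$, and a ground state of $K_s+\lambda_sN$ with gap $\Delta$.*

*Then $H_s=K_s+\lambda_sN+V_s$ has a ground state $\rho_s$ with gap $\Delta/2$, which is its only ground state if $\lambda_s>0$. Moreover $\rho_s=\tau_s\rho_0$, where $\tau_s$ is the evolution of a continuous time-dependent interaction of uniform size.*

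*Proof.* Fix $s$ and omit it from the notation. For a finite box $\Lambda$ and an interaction $H$, put
$$H_x^\Lambda=\mathbb E_\Lambda(H_x)-\omega_+(H_x),\qquad H^\Lambda=\sum_xH_x^\Lambda\in\mathcal A_\Lambda.$$
The sum converges absolutely, and the size of $(H_x^\Lambda)$ is uniform in $\Lambda$. The hypotheses, applied to $A\in\mathcal A_\Lambda$, give
$$K^\Lambda|+\rangle=0,\qquad K^\Lambda\ge0,\qquad K^\Lambda+\lambda N_\Lambda\ge\Delta(1-|+\rangle\langle+|).$$

Let $H(t)=K^\Lambda+\lambda N_\Lambda+tV^\Lambda$, with associated maps $\mathcal F_t,\mathcal J_t$ from (L3). Define the spectral flow by $\dot U_t=i\mathcal J_t(V^\Lambda)U_t$ and $U_0=1$. Since $i[H(t),\mathcal J_t(A)]=\mathcal F_t(A)-A$,
$$U_t^*H(t)U_t=K^\Lambda+\lambda N_\Lambda+\sum_xY_x,\qquad Y_x=\int_0^tU_{t'}^*\mathcal F_{t'}(V_x^\Lambda)U_{t'}\,dt'.$$
For $\varepsilon\le1$, (L3) shows that $Y$ has size $(C_1\varepsilon\lambda,\mu_1)$, where $C_1,\mu_1$ depend only on $C,\mu,\Delta$.

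Suppose that $H(t')$ has a simple lowest eigenvalue and gap at least $\Delta/4$ for all $t'\le t$. Its ground vector is then $U_{t'}|+\rangle$ [BMNS, Proposition 2.4]. By the choice of $w$, this is an eigenvector of every $\mathcal F_{t'}(A)$. Hence $(Y_x-\omega_+(Y_x))_x$ is reduced. By (7.1), for small $\varepsilon$ its sum is at least $-\frac\lambda2N_\Lambda$. Writing $E(t)$ for the lowest eigenvalue, we get
$$U_t^*H(t)U_t-E(t)\ge\tfrac12(K^\Lambda+\lambda N_\Lambda).\tag{7.3}$$
So the gap at $t$ is in fact at least $\Delta/2$. By continuity of eigenvalues, (7.3) holds for all $t\in[0,1]$.

Let $\Lambda\uparrow\mathbb Z^2$. By (L3), $\operatorname{Ad}U_1$ converges to an LGA $\gamma$, with uniform locality bounds. The finite-volume ground states converge to $\rho=\gamma\omega_+$, and (7.3) gives
$$\omega_+(A^*[\gamma^{-1}H,A])\ge\tfrac12\,\omega_+(A^*[K+\lambda N,A])$$
for all local $A$. This proves the gap. If $\lambda>0$, Lemma 7.1 gives uniqueness.

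Finally, the matrices $H_s^\Lambda$ are affine in $s$ and have gap at least $\Delta/2$. Their ground states are therefore transported by the spectral flow in $s$. By (L3), this flow converges to the required $\tau_s$. ∎

**Proof of Theorem C.** Write $\omega_\Phi=\alpha\omega_+$. Let $\tau_t$ be a symmetric evolution with $\tau_1\omega_\Phi=\omega_{\Phi'}$. Put $\alpha_t=\tau_t\alpha$ and
$$H^t_x=\sum_{g\in G}\beta_g\alpha_t(q_x),\qquad\Psi^t_x=\Pi_{B_R(x)}(H_x^t).$$
Each $\Psi^t$ is an invariant finite-range interaction. Since $\alpha_t\omega_+$ is invariant, the terms of $K^t:=\alpha_t^{-1}H^t-N$ are positive and have zero expectation in $\omega_+$. So $\omega_+$ is a ground state of $K^t$.

Consider the piecewise linear path through
$$\Phi,\ \Psi^0,\ \Psi^{1/J},\ \Psi^{2/J},\ \dots,\ \Psi^1,\ \Phi'.$$
For $|t-t'|\le1/J$, the interactions $\alpha_t^{-1}(\Psi^{t'}-H^t)$ have a size $(C,\mu)$ independent of $R,J,t,t'$. The norms of their terms tend to zero uniformly as $R,J\to\infty$. Using $\min(\delta,Ce^{-r^\mu})\le\sqrt{C\delta}\,e^{-r^\mu/2}$, we see that they have size $(\varepsilon,\mu/2)$ with $\varepsilon$ as small as we wish.

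For large $R,J$, Lemma 7.2 therefore applies to each segment, as follows.

* On the first segment, apply $\alpha_0^{-1}$ and take
$$K_s=(1-s)\alpha_0^{-1}\Phi+sK^0,\qquad\lambda_s=s,\qquad V_s=s\,\alpha_0^{-1}(\Psi^0-H^0).$$
The gap of $K_s+sN$ is at least the minimum of $1$ and the gap of $\Phi$. At $s=0$, uniqueness holds by assumption.
* On the segment from $\Psi^t$ to $\Psi^{t'}$, apply $\alpha_t^{-1}$ and take
$$K_s=K^t,\qquad\lambda_s=1,\qquad V_s=\alpha_t^{-1}\big((1-s)\Psi^t+s\Psi^{t'}-H^t\big).$$
* The last segment is treated like the first, using $\alpha_1^{-1}$.

So the path lies in $\mathcal P_{UG\beta}$ and satisfies (P2).

On each segment, the ground states $\omega_s$ evolve under a continuous interaction of uniform size. Hence $\omega_s(A)$ is $C^1$ for $A\in\mathcal A_Z$, with derivative bounded by $C|Z|\|A\|$. For $A$ as in (P3), telescope with $\Pi_{[-n,n]^2}$. The differentiated series is dominated by a multiple of $\sum_n n^2e^{-n^\eta}$, which proves (P3) on each segment.

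Finally, reparametrize each of the finitely many segments smoothly, with zero derivative at its ends. The concatenated path satisfies (P1)–(P3). ∎

## 8. Proofs of the classification results

**Proof of Theorem B.** Let $k$ be a multiple of $|G|$. Then $U^{\otimes k^2}$ is trivial on $G_0$, so it is a representation of $\Gamma$. For $g\notin G_0$ we have $|\operatorname{Tr}U(g)|<d$. By character orthogonality, an irreducible representation $\pi$ of $\Gamma$ occurs in $U^{\otimes k^2}$ with multiplicity
$$(1+o(1))\,d^{k^2}\dim\pi/|\Gamma|\qquad(k\to\infty).$$
Fix $k$ so large that $U^{\otimes k^2}$ contains the regular representation of $\Gamma$.

Regard each block $kx+[0,k)^2$ as one site. This adds no degrees of freedom. It does not change the classes of LGAs, circuits, their symmetric versions, or SPT states. The blocked system satisfies (R) for the group $\Gamma$. Define $\bar h$ to be its Ogata index.

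By (O2), $\bar h$ is invariant under symmetric LGAs. By Lemma 3.2 and Proposition 3.3, every value is attained by a model state, which is a circuit SPT state.

Let $\omega,\omega'$ have the same $\bar h$. Apply Corollary 6.2 to both, with a common $L$. The resulting model states have the same index, so Proposition 3.3 relates them by a symmetric circuit. This proves statements 1 and 2.

It remains to show that $h$ is the inflation of $\bar h$. By (O2) and Corollary 6.2, it suffices to check this on model states. If $\Gamma$ is trivial, it follows from (O4). Otherwise, repeat the proof of Proposition 3.3 on the original lattice, with ancillas $\mathbb C[\Gamma]$ on which $G$ acts through $\Gamma$. Swap the regular subspace of the block at each vertex $v$ with the ancilla at $kv$. The original system is left in a $\beta^U$-invariant product of block states, which has trivial index by (O4). On the ancillas, the same calculation gives $c_\theta$ evaluated on the images of its arguments in $\Gamma$. This is the inflated cocycle. ∎

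**Proof of Theorem A.** For $\Phi\in\mathcal P_{SL\beta}$, the state $\omega_\Phi$ is invariant by uniqueness and SRE by (O1). Put $\bar h(\Phi)=\bar h(\omega_\Phi)$. By (O1) and Theorem B, this is constant on phases and inflates to $h$. By Theorems B and C, it separates phases.

For surjectivity, take an admissible $\theta$ with any prescribed class. The projections (3.3) define a uniformly bounded, invariant, finite-range interaction $\Phi_\theta$. We have $r_x\ge D_\theta(q_x)$ and $\omega_\theta(r_x)=0$. Lemma 7.1, applied to $D_\theta^{-1}\Phi_\theta$ on the blocked lattice, shows that $\omega_\theta$ is the unique gapped ground state of $\Phi_\theta$.

This state is SRE. Theorem C for the trivial group shows that $\Phi_\theta$ is $\sim$-equivalent to an on-site interaction. Thus $\Phi_\theta\in\mathcal P_{SL\beta}$, and $\bar h(\Phi_\theta)=[c_\theta]$. ∎

**Proof of Corollary D.** Let $m$ be a common multiple of the site dimensions $d_x$. Stack the site $x$ with $\mathbb C[G]\otimes\mathbb C^{m/d_x}$ in an invariant vector. The tensor product of any representation with the regular one is a multiple of the regular one. So every site becomes isomorphic to $\mathbb C[G]\otimes\mathbb C^m$, on which the action is faithful. Any two systems can be brought to this form with the same $m$.

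By (O2) and (O4), the resulting index is independent of the choices, is invariant under stable equivalence, and is multiplicative. Theorem B now gives part 1.

On such a system, define the diagonal gates of $D_\theta$ to act only on the factors $\mathbb C[G]$. They still prepare $\omega_\theta$. This circuit depends only on $\nabla\theta$, so it commutes with $\beta$ when $\theta$ is admissible. Composing it with the inverse of the symmetric circuit from Corollary 6.2 gives a symmetric entangler. This proves part 2.

For part 3, forgetting the symmetry is a homomorphism from $\mathcal I_G$ to the abelian group $\mathcal I_{\{1\}}$. It has a section, given by letting $G$ act trivially. Its kernel consists of the stable classes of SPT states, which form the group $H^3(G,\mathbb T)$ by part 1. Hence $\mathcal I_G$ is a group and splits as claimed. ∎
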